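\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\del}{\partial}
\newcommand{\sm}{\setminus}
\newcommand{\e}{\varepsilon}

\title{$\chi$-slice links that are not $\chi$-ribbon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a link which bounds a smooth surface of Euler characteristic one in the 4-ball, but no ribbon surface of Euler characteristic one. This answers a question of Donald and Owens, and disproves the Euler characteristic form of the slice-ribbon conjecture for links. In fact the slice and ribbon Euler characteristics can be arbitrarily far apart, whether or not the surfaces are required to be orientable. The proof uses band sums to pin down the topological type of a surface, and then extracts from a ribbon surface a solution to an equation that has none in the free group.
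\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The slice-ribbon conjecture, which goes back to a question of Fox \cite{Fox}, predicts that a knot bounding a smooth disc in $B^4$ also bounds one without local maxima. It is the first case of a more general question: can the simplest surface bounded by a link always be chosen to have no local maxima?

Throughout the paper, a \emph{surface} in $B^4$ is compact, smoothly and properly embedded, and without closed components. It may be disconnected or non-orientable. It is \emph{ribbon} if, after an isotopy, the radius restricts to a Morse function with no interior local maxima. Following Donald and Owens \cite{DO}, a link is \emph{$\chi$-slice} (resp.\ \emph{$\chi$-ribbon}) if it bounds a surface (resp.\ a ribbon surface) of Euler characteristic $1$. For knots these are the usual notions. Donald and Owens asked whether every $\chi$-slice link is $\chi$-ribbon. The oriented counterpart is whether $\chi_s(L)=\chi_r(L)$ for every oriented link $L$, where $\chi_s$ and $\chi_r$ are the maximal Euler characteristics of an oriented surface and of an oriented ribbon surface with boundary $L$.

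We show that both questions have a negative answer.

\begin{theorem}\label{thm:main}
For every $n\geq1$ there is a link $L_n\subset S^3$ which bounds an orientable surface of Euler characteristic $1$ in $B^4$, and such that every ribbon surface $Q$ with boundary $L_n$, orientable or not, has $\chi(Q)\leq 1-n$.

In particular, $L_n$ is $\chi$-slice but not $\chi$-ribbon, and $\chi_s(L_n)-\chi_r(L_n)\geq n$ for a suitable orientation of $L_n$.
\end{theorem}

Earlier results pointed the other way. Lisca's work \cite{Lisca} implies that $\chi$-slice 2-bridge links are $\chi$-ribbon (see \cite{DO}), and Rudolph \cite{Rudolph} deduced from a theorem of Kronheimer and Mrowka \cite{KM} that $\chi_s=\chi_r$ for quasipositive links. To our knowledge, no link was known for which local maxima improve the Euler characteristic of a smooth surface in $B^4$.

The only property of a ribbon surface $Q$ that we use is that
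\[
\pi_1(S^3\sm\del Q)\longrightarrow\pi_1(B^4\sm Q)
\]
is onto. As in the work of Casson and Gordon \cite{CG}, we call a surface with this property \emph{homotopy-ribbon}, and we prove the bound of Theorem \ref{thm:main} for all such surfaces. Our links are thus of a different nature from the potential counterexamples of Gompf, Scharlemann and Thompson \cite{GST}, which bound homotopy-ribbon discs by construction. They also show that no fixed number of local maxima is enough.

\begin{corollary}\label{cor:maxima}
Every surface of Euler characteristic $1$ with boundary $L_n$, on which the radius is a Morse function, has at least $n/2$ local maxima.
\end{corollary}

The plan of the proof is taken from Marengon and McDonald \cite{MM}, who built on an argument of Miyazaki and Yasuhara \cite{MY} to find a link that is not slice in $\mathbb{CP}^2\#\overline{\mathbb{CP}^2}$. They tie local knots into the components of a link, so that band sums of components are connected sums. Obstructions for knots, applied to these band sums, then eliminate the possibilities for the unknown surface. In \cite{MM} the unknown is a pair of homology classes. For us it is the topological type of the surface, and we deal with it in three steps:
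\begin{itemize}
\item band sums and a genus bound for knots force certain components of the link to lie on the same component of the surface;
\item an Euler characteristic count then shows that the surface contains two discs and two further planar surfaces with prescribed boundaries;
\item linking numbers in the universal cover of the complement of the two discs produce a solution $u$ of the equation
\begin{equation}\label{eq:main}
uc=bu^2,
\end{equation}
where $b$ and $c$ are meridians of the discs.
\end{itemize}
The last step is the one that tells slice from ribbon. The two discs bound an unlink. If they are ribbon, the group of their complement is free on $b$ and $c$, and \eqref{eq:main} has no solution there. On the other hand, the unlink bounds non-ribbon discs for which a solution exists. That equations of this kind govern the groups of link concordances is an insight of Levine \cite{Levine}; see also \cite{CL}. What we add is a way to make a link record such an equation.

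The assumptions on the link are introduced as they are needed, and are collected in the Appendix.

\begin{remark}
The argument relies on surfaces which are disconnected and have components other than discs. It does not decide Fox's conjecture for knots, nor its version for links bounding disjoint discs.
\end{remark}

\section{Review of the obstructions}

In this section we collect the two obstructions that we need. The first holds for every smooth surface, while the second is specific to homotopy-ribbon ones.

\subsection{The unoriented genus bound}

For a knot $J$, set $\phi(J):=\upsilon(J)-\sigma(J)/2$, where $\upsilon(J)=\Upsilon_J(1)$ comes from knot Floer homology and $\sigma$ is the signature. The invariant $\phi$ is additive under connected sum, does not depend on the orientation of $J$, and changes sign under mirroring.

\begin{theorem}[\cite{OSS}]\label{thm:OSS}
If a knot $J$ bounds a connected surface $Q\subset B^4$, orientable or not, then $|\phi(J)|\leq b_1(Q)$.
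\end{theorem}

The torus knot $T_{3,4}$ has $\upsilon=-2$ and $\sigma=-6$, so $\phi(T_{3,4})=1$. For $a\in\Z$ we write $aT_{3,4}$ for the connected sum of $|a|$ copies of $T_{3,4}$ if $a\geq0$, and of its mirror if $a<0$. Thus $\phi(aT_{3,4})=a$.

\subsection{Homotopy-ribbon discs for the unlink}\label{sec:hr}

Suppose that the radius is a Morse function on a surface $Q$. The exterior of $Q$ is then obtained from a collar on the exterior of $\del Q$ by attaching a 1-handle for each local maximum, together with handles of higher index (see \cite{Gordon} and \cite[Section 6.2]{GS}). The generator of $\pi_1$ given by such a 1-handle is a meridian of $Q$. In particular, ribbon surfaces are homotopy-ribbon.

If $Q$ is homotopy-ribbon, then so is any union $Q'$ of components of $Q$, because $\pi_1(B^4\sm Q)\to\pi_1(B^4\sm Q')$ is onto.

Let $U$ be the 2-component unlink, and let $F:=\pi_1(S^3\sm U)$, a free group of rank $2$. The next lemma is a standard application of Stallings' theorem.

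\begin{lemma}\label{lem:unlink}
Let $D$ be a homotopy-ribbon surface consisting of two discs, with $\del D=U$. Then $F\to\pi_1(B^4\sm D)$ is an isomorphism, and the universal cover of $B^4\sm D$ has $H_2=0$.
\end{lemma}

\begin{proof}
Let $E$ be the exterior of $D$. By Alexander duality, $H_1(E)\cong\Z^2$ is generated by the meridians and $H_2(E)=0$. Hence $F\to\pi_1(E)$ is an isomorphism on $H_1$ and is onto on $H_2$. By \cite{Stallings}, such a map induces isomorphisms on all lower central quotients. Since $F$ is residually nilpotent, the map is injective. It is surjective by hypothesis.

The boundary $\del E$ is connected and $\pi_1(\del E)\to\pi_1(E)$ is onto. Therefore, for every $\Z[F]$-module $V$,
\[
H^i(E;V)\cong H_{4-i}(E,\del E;V)=0\qquad\text{for } i\geq3.
\]
It follows that the chain complex of the universal cover $\widetilde E$ is chain homotopy equivalent to a complex $C_2\to C_1\to C_0$ of finitely generated projective $\Z[F]$-modules (cf.\ \cite{Wall}). Let $B_1$ be the image of $C_2$. The sequence $0\to B_1\to C_1\to C_0\to\Z\to0$ is exact and $\Z$ has projective dimension $1$, so $B_1$ is projective. Thus $H_2(\widetilde E)$ is a direct summand of $C_2$. Consequently it is finitely generated and projective, and $\Z\otimes_{\Z[F]}H_2(\widetilde E)$ injects into $H_2(E)=0$. Finitely generated projective $\Z[F]$-modules are free \cite{Bass}, so $H_2(\widetilde E)=0$.
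\end{proof}

\subsection{Linking numbers in the universal cover}

By a \emph{meridian} of a link or of a surface we mean any element of the fundamental group of the complement which is freely homotopic to a small normal circle, with either orientation.

\begin{lemma}\label{lem:linking}
Let $D$ be as in Lemma \ref{lem:unlink}. Let $S$ be a connected planar surface disjoint from $D$, whose boundary components are null-homotopic in $S^3\sm U$. Write $g\mapsto\bar g$ for the map
\[
\pi_1(B^4\sm(D\cup S))\longrightarrow\pi_1(B^4\sm D)=F,
\]
and let $H$ be its kernel. Then there is a homomorphism $\lambda\colon H\to\Z[F]$ such that:
\begin{itemize}
\item $\lambda(ghg^{-1})=\bar g\,\lambda(h)$ for all $h\in H$ and all $g$;
\item if $m$ is a meridian of $S$, then $\lambda(m)=\pm y$ for some $y\in F$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $p\colon X\to B^4\sm D$ be the universal cover, and let $Y:=X\sm p^{-1}(S)$, so that $\pi_1(Y)=H$. Since $S$ is planar, $\pi_1(S)$ is normally generated by the boundary curves, and so it maps trivially to $F$. Hence $p^{-1}(S)$ consists of copies of $S$, which $F$ permutes freely and transitively. Lemma \ref{lem:unlink} gives $H_1(X)=H_2(X)=0$. The exact sequence of the pair and the Thom isomorphism then give
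\[
H_1(Y)\cong H_2(X,Y)\cong H_0(p^{-1}(S))\cong\Z[F]
\]
as left $\Z[F]$-modules, where the normal circles of the lifts of $S$ correspond to the elements of $\pm F$. Let $\lambda$ be the Hurewicz map $H\to H_1(Y)$. It turns conjugation into the action by deck transformations.
\end{proof}

\section{Non-ribbon surfaces in the 4-ball}

We now turn to constructions. The first one produces discs for the unlink in whose complement Equation \eqref{eq:main} can be solved, together with a pair of pants that carries the solution.

\begin{proposition}\label{prop:tree}
The 5-component unlink $U_1\cup U_2\cup M_0\cup M_1\cup M_2$ bounds a surface $\Sigma$ with the following properties:
\begin{itemize}
\item $\Sigma$ consists of two discs, with boundaries $U_1$ and $U_2$, and of a pair of pants, with boundary $M_0\cup M_1\cup M_2$;
\item the group of the unlink has a free basis $b,c,m_0,m_1,m_2$, made of meridians of the five components in the given order, whose images in $\pi_1(B^4\sm\Sigma)$ satisfy
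\begin{equation}\label{eq:z}
zc=bz^2,\qquad zm_0z^{-1}=m_1,\qquad zm_1z^{-1}=m_2
\end{equation}
for some $z\in\pi_1(B^4\sm\Sigma)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\mathcal S=S_1\cup S_2\cup S_3\subset S^4$ be the trivial link of three 2-spheres. Its group is free on meridians $x_1,x_2,x_3$. Put $z:=x_1^{-1}x_2$, and consider the five meridians
\[
b:=x_1,\qquad c:=z^{-1}x_2z,\qquad m_j:=z^jx_3z^{-j}\quad(j=0,1,2).
\]
They satisfy \eqref{eq:z}, since $zc=x_2z=x_1z^2$.

Represent each of them by a small normal circle and an arc from the basepoint to the centre of that circle. By general position we can take the five arcs to be embedded, to meet each other only at the basepoint, and to meet $\mathcal S$ only at their other ends. Their union is a tree $\Gamma$, with one leaf on $S_1$, one on $S_2$ and three on $S_3$.

Let $B_0$ be a regular neighbourhood of $\Gamma$, and push the basepoint to $\del B_0$. The pair $(B_0,B_0\cap\mathcal S)$ is a boundary connected sum of five standard pairs $(B^4,B^2)$. Hence $\del B_0\cap\mathcal S$ is a 5-component unlink, and its group has a free basis of meridians mapping to $b,c,m_0,m_1,m_2$.

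The closure of $S^4\sm B_0$ is a standard 4-ball $B^4$. Let $\Sigma:=\mathcal S\cap B^4$. It is obtained by removing one disc from each of $S_1$ and $S_2$, and three discs from $S_3$. Finally, $B^4\sm\Sigma$ is a deformation retract of $S^4\sm(\mathcal S\cup\Gamma)$. As $\Gamma$ has codimension $3$, the map $\pi_1(B^4\sm\Sigma)\to\pi_1(S^4\sm\mathcal S)$ is an isomorphism.
\end{proof}

Consider the words
\begin{equation}\label{eq:words}
\kappa:=m_0\cdot m_1^3\cdot c\,m_0^9\,c^{-1}
\qquad\text{and}\qquad
\kappa':=m_1\cdot m_2^3\cdot b\,m_2^9\,b^{-1}.
\end{equation}
By \eqref{eq:z} we have $(zc)m_0(zc)^{-1}=bz^2m_0z^{-2}b^{-1}=bm_2b^{-1}$, and therefore
\begin{equation}\label{eq:conj}
z\kappa z^{-1}=\kappa'\qquad\text{in }\pi_1(B^4\sm\Sigma).
\end{equation}
We turn this relation into an embedded surface with the tubes familiar from Norman's trick \cite{Norman}.

\begin{lemma}\label{lem:annulus}
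Let $K$ and $K'$ be disjoint knots in $S^3\sm\del\Sigma$ representing the conjugacy classes of $\kappa$ and $\kappa'$. For some $k\geq1$ there is a connected planar surface $A$, disjoint from $\Sigma$, whose boundary consists of $K$, $K'$, and $k$ small normal circles of $K$.
\end{lemma}

\begin{proof}
By \eqref{eq:conj}, $K$ and $K'$ cobound a properly immersed annulus in $B^4\sm\Sigma$ whose only singularities are $k$ transverse double points. Adding a local kink if necessary, we may assume $k\geq1$. In the domain of the immersion, join one preimage of each double point to $K$ by an embedded arc. Choose these arcs to be disjoint and to miss all other preimages of double points.

At each double point, remove a small disc from the sheet that does not contain the arc, and glue in the normal circle bundle of the annulus over the arc. This removes the double point and adds a normal circle of $K$ to the boundary. The result is an embedded annulus with $k$ holes. If the tubes are thin, it is disjoint from $\Sigma$.
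\end{proof}

The last construction allows us to tie local knots into a link without changing the topology of a surface that it bounds.

\begin{lemma}\label{lem:tie}
Let $P$ be a surface, let $\gamma\subset P$ be an embedded arc joining two boundary components $C$ and $C'$, and let $J$ be a knot. Then $P$ can be modified near $\gamma$ into a diffeomorphic surface, whose boundary is obtained from $\del P$ by tying $J$ locally into $C$ and the mirror of $J$ locally into $C'$.
\end{lemma}

\begin{proof}
A neighbourhood of $\gamma$ in $(B^4,P)$ has the form $[0,1]\times(B^3,\delta)$, where $\delta$ is a diameter. Replace $\delta$ with an arc that has the same ends and is knotted as $J$. The two balls $\{0\}\times B^3$ and $\{1\}\times B^3$ inherit opposite orientations from $S^3$, so the two local knots are mirrors of each other.
\end{proof}

\section{A \texorpdfstring{$\chi$}{chi}-slice link that is not \texorpdfstring{$\chi$}{chi}-ribbon}

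Fix $n\geq1$. In this section $L$ is a link with $\ell$ components, and $Q$ is a surface with
\begin{equation}\label{eq:Q}
\del Q=L\qquad\text{and}\qquad\chi(Q)>1-n.
\end{equation}
We will impose three assumptions on $L$, which together prevent $Q$ from being homotopy-ribbon. At the end we check that they can be satisfied simultaneously.

\subsection{The blocks of the link}

Our first assumption makes $L$ $\chi$-slice.
\begin{itemize}
\item[\textbf{(A1)}] $L$ bounds a surface $P$ with $\chi(P)=1$, all of whose components are planar.
\end{itemize}
We fix such a $P$. The boundary of a component of $P$ will be called a \emph{block}, so the blocks partition the components of $L$. Our first aim is to show that most of $Q$ has the same topological type as $P$.

\subsection{Band sums}

Suppose that $L$ is obtained from a link $L^\circ$ by tying the local knot $w(C)T_{3,4}$ into each component $C$, where $w(C)\in\Z$. For a sublink $T\subset L$, let $T^\circ$ be the corresponding sublink of $L^\circ$, and let $w(T)$ be the sum of $w(C)$ over the components of $T$.

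For each non-empty $T$, with $|T|$ components, choose $|T|-1$ bands that fuse $T^\circ$ into a knot $J_T$. The bands need not avoid the other components of $L^\circ$. Set
\begin{equation}\label{eq:theta}
\theta:=2\ell+n+\max_T|\phi(J_T)|.
\end{equation}
Note that $\theta$ does not depend on the weights $w(C)$. We assume that these are large, in the following sense.
\begin{itemize}
\item[\textbf{(A2)}] $L$ is obtained from a link $L^\circ$ as above, and $|w(T)|\geq\theta$ for every sublink $T$ that is not a union of blocks.
\end{itemize}

\begin{lemma}\label{lem:blocks}
Suppose that $L$ satisfies \textup{(A1)} and \textup{(A2)}, and that $Q$ satisfies \eqref{eq:Q}. Then the boundary of each component of $Q$ is a union of blocks.
\end{lemma}

\begin{proof}
Let $Q_0$ be a component of $Q$, and let $T:=\del Q_0$. Since $Q$ has no closed components,
\[
b_1(Q_0)\leq b_1(Q)=b_0(Q)-\chi(Q)<\ell+n.
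\]
We can place the local knots in small balls away from the bands chosen for $T^\circ$. The same bands then fuse $T$ into a knot $J$, which is the connected sum of $J_T$ and of the knots $w(C)T_{3,4}$ for $C\subset T$. Thus $\phi(J)=\phi(J_T)+w(T)$.

Attaching the bands to $Q_0$ in a collar of $S^3$ gives a connected surface with boundary $J$ and first Betti number $b_1(Q_0)+|T|-1<2\ell+n$. By Theorem \ref{thm:OSS},
\[
|w(T)|\leq|\phi(J)|+|\phi(J_T)|<\theta,
\]
and the conclusion follows from (A2).
\end{proof}

\subsection{Counting components}

We say that a block is \emph{good} if it is the whole boundary of a planar component of $Q$, and \emph{bad} otherwise.

\begin{lemma}\label{lem:count}
Suppose that $L$ satisfies \textup{(A1)} and \textup{(A2)}, and that $Q$ satisfies \eqref{eq:Q}. Then fewer than $n$ blocks are bad.
\end{lemma}

\begin{proof}
Let $Q_1,\dots,Q_s$ be the components of $Q$. By Lemma \ref{lem:blocks}, $\del Q_a$ is a union of $j_a\geq1$ blocks. Write $\chi(Q_a)=2-h_a-|\del Q_a|$, so that $h_a\geq0$, with equality exactly when $Q_a$ is planar. Since $P$ has $\sum_aj_a$ components, all of them planar, $\chi(P)=2\sum_aj_a-\ell$. Hence
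\[
\sum_{a=1}^s\bigl(2(j_a-1)+h_a\bigr)=\chi(P)-\chi(Q)<n.
\]
The $a$-th summand vanishes if $j_a=1$ and $h_a=0$, that is, if $\del Q_a$ is a good block. In every other case it is at least $j_a$. So the sum is at least the number of bad blocks.
\end{proof}

\subsection{Ruling out the planar surfaces}

Let $R$ be a link which is partit into four sublinks $U_1$, $U_2$, $M$ and $N$. We call $R$ a \emph{test link} if the following hold:
\begin{enumerate}
\item[(i)] $U_1$ and $U_2$ are the components of a 2-component unlink $U$;
\item[(ii)] $M$ has three components $M_0,M_1,M_2$, each null-homotopic in $S^3\sm U$;
\item[(iii)] there are elements $b,c,m_0,m_1,m_2$ of $\pi_1(S^3\sm(U\cup M))$ such that $b$ and $c$ map to a free basis of $F=\pi_1(S^3\sm U)$, and $m_j$ is a meridian of $M_j$;
\item[(iv)] in $S^3\sm(U\cup M)$, two components of $N$ represent the conjugacy classes of the words $\kappa$ and $\kappa'$ of \eqref{eq:words}, and the other components are null-homotopic.
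\end{enumerate}
Our last assumption is the following.
\begin{itemize}
\item[\textbf{(A3)}] $L$ contains $n$ disjoint test links, in each of which $U_1$, $U_2$, $M$ and $N$ are blocks.
\end{itemize}

\begin{lemma}\label{lem:nosolution}
Equation \eqref{eq:main} has no solution in the free group on $b$ and $c$.
\end{lemma}

\begin{proof}
Map $b$ and $c$ to distinct transpositions in the symmetric group on three letters. If $uc=bu^2$ there, then comparing signs shows that $u$ is even. Hence $u^3=1$ and $bub^{-1}=u^{-1}$. It follows that $uc=bu^2=u^{-2}b=ub$, so $c=b$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:test}
A test link does not bound a homotopy-ribbon surface made of four connected planar surfaces with boundaries $U_1$, $U_2$, $M$ and $N$.
\end{lemma}

\begin{proof}
Suppose that it does. Let $D$ be the union of the two discs bounded by $U_1$ and $U_2$, and let $S$ and $S'$ be the components bounded by $M$ and $N$. As noted in Section \ref{sec:hr}, $D$ is homotopy-ribbon. By (ii), Lemma \ref{lem:linking} applies to $D$ and $S$. Write $\lambda(m_j)=\e_jy_j$, with $\e_j=\pm1$ and $y_j\in F$. The words $\kappa$ and $\kappa'$ are products of conjugates of the $m_j$, so they lie in $H$, and
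\begin{align*}
\lambda(\kappa)&=\e_0\,y_0+3\e_1\,y_1+9\e_0\,cy_0,\\
\lambda(\kappa')&=\e_1\,y_1+3\e_2\,y_2+9\e_2\,by_2.
\end{align*}

The planar surface $S'$ lies in $B^4\sm(D\cup S)$. By (iv), we can cap off all but two of its boundary components with singular discs in $S^3\sm(U\cup M)$. The resulting singular annulus shows that $\kappa$ is conjugate to $\kappa'$ or to its inverse in $\pi_1(B^4\sm(D\cup S))$. Hence $u\lambda(\kappa)=\e\lambda(\kappa')$ for some $u\in F$ and $\e=\pm1$. Explicitly,
\begin{equation}\label{eq:ring}
\e_0\,uy_0+3\e_1\,uy_1+9\e_0\,ucy_0=\e\e_1\,y_1+3\e\e_2\,y_2+9\e\e_2\,by_2
\end{equation}
in $\Z[F]$.

Two elements of $\pm F$ that are congruent modulo $3\Z[F]$ are equal. Reducing \eqref{eq:ring} modulo $3$, we see that the first terms of the two sides agree. Cancel them, divide by $3$, and repeat the argument: the second terms agree, and hence so do the third. We obtain
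\[
uy_0=y_1,\qquad uy_1=y_2,\qquad ucy_0=by_2.
\]
Thus $ucy_0=bu^2y_0$. So $u$ solves Equation \eqref{eq:main} in $F$, which contradicts Lemma \ref{lem:nosolution}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The lemmas above combine into the following statement.

\begin{theorem}\label{thm:assumptions}
If $L$ satisfies \textup{(A1)--(A3)}, then every homotopy-ribbon surface $Q$ with boundary $L$ has $\chi(Q)\leq1-n$.
\end{theorem}

\begin{proof}
Suppose that $\chi(Q)>1-n$. By Lemma \ref{lem:count}, in one of the $n$ test links of (A3) all four blocks are good. The four components of $Q$ bounded by these blocks are planar, and their union is homotopy-ribbon. This contradicts Lemma \ref{lem:test}.
\end{proof}

It remains to produce a link satisfying the assumptions.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Sigma$ and $A$ be the surfaces of Proposition \ref{prop:tree} and Lemma \ref{lem:annulus}. The surface $\Sigma\cup A$ has four planar components, and
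\[
\chi(\Sigma\cup A)=1+1-1-k=1-k.
\]
Its boundary is a test link, with $N=\del A$. Take the boundary connected sum, away from the surfaces, of $n$ copies of $(B^4,\Sigma\cup A)$ and of $1+n(k-1)$ standard pairs $(B^4,B^2)$. We get a surface $P^\circ\subset B^4$ with planar components and $\chi(P^\circ)=1$. The link $L^\circ:=\del P^\circ$ satisfies (A1) and (A3). Choose the knots $J_T$ for $L^\circ$, and define $\theta$ by \eqref{eq:theta}.

On each component of $P^\circ$, select one boundary circle and join it to each of the other boundary circles by an arc, so that all the arcs are embedded and disjoint. Call them $\gamma_1,\dots,\gamma_r$. Apply Lemma \ref{lem:tie} to each $\gamma_i$, tying $-2^i\theta\,T_{3,4}$ into the selected circle and $2^i\theta\,T_{3,4}$ into the circle at the other end. Let $P$ be the resulting surface, and let $L_n:=\del P$.

Since $P$ is diffeomorphic to $P^\circ$, the link $L_n$ satisfies (A1). For a sublink $T\subset L_n$ we have
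\[
w(T)=\theta\sum_{i=1}^r\eta_i\,2^i,\qquad\eta_i\in\{0,\pm1\},
\]
where $\eta_i\neq0$ if and only if exactly one end of $\gamma_i$ lies on $T$. If $T$ is not a union of blocks, then some $\eta_i$ is non-zero. The last non-zero term of the sum is larger in absolute value than all the others together, so the sum is a non-zero integer and $|w(T)|\geq\theta$. This proves (A2).

No arc ends on a copy of $U_1$ or $U_2$, because these circles bound disc components of $P^\circ$. Every other component is changed only by a local knot inside a thin tubular neighbourhood of itself. This affects neither its homotopy class in that neighbourhood, nor its meridian, nor any homotopy taking place outside the neighbourhood. Hence conditions (i)--(iv) are preserved, and $L_n$ satisfies (A3).

The surface $P$ is orientable and has Euler characteristic $1$. Ribbon surfaces are homotopy-ribbon, so Theorem \ref{thm:assumptions} gives the required bound. For the last assertion of the theorem, orient $L_n$ as the boundary of $P$.
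\end{proof}

\section{Surfaces with many local maxima}

Since Theorem \ref{thm:assumptions} applies to all homotopy-ribbon surfaces, it also measures how far the surfaces bounded by $L_n$ are from being ribbon.

\begin{proof}[Proof of Corollary \ref{cor:maxima}]
Let $Q$ be a surface with $\del Q=L_n$ and $\chi(Q)=1$, having $d$ local maxima. By Section \ref{sec:hr}, $\pi_1(B^4\sm Q)$ is generated by the image of $\pi_1(S^3\sm L_n)$ and by $d$ meridians $x_1,\dots,x_d$.

Fix a meridian $m$ of $L_n$. The paths used to base $x_i$ and $m$ concatenate to an arc with both ends on $Q$. After a perturbation, these $d$ arcs are embedded in the interior of $B^4$, are disjoint, and meet $Q$ only at their ends. Let $Q'$ be obtained by adding a tube to $Q$ along each of them. By Van Kampen's theorem, $\pi_1(B^4\sm Q')$ is the quotient of $\pi_1(B^4\sm Q)$ by relations $x_i=m^{\pm1}$ (cf.\ \cite{Boyle}). Hence $Q'$ is homotopy-ribbon, and Theorem \ref{thm:assumptions} gives $1-2d=\chi(Q')\leq1-n$.
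\end{proof}

\appendix

\section*{Appendix: Assumptions on the link \texorpdfstring{$L$}{L}}

\begin{itemize}
\item[(A1)] $L$ bounds a surface $P$ with $\chi(P)=1$, all of whose components are planar. Their boundaries are the blocks of $L$.
\item[(A2)] $L$ is obtained from a link $L^\circ$ by tying $w(C)T_{3,4}$ into each component $C$, and $|w(T)|\geq\theta$ for every sublink $T$ that is not a union of blocks. Here $\theta$ is given by \eqref{eq:theta}.
\item[(A3)] $L$ contains $n$ disjoint test links, in each of which $U_1$, $U_2$, $M$ and $N$ are blocks.
\end{itemize}

\end{document}
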